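\documentclass[a4paper]{article}

\usepackage{amsfonts, amssymb, amsthm, amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\scp}[2]{\langle #1, #2 \rangle}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The minimal curvature of closed surfaces in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider immersions of a closed surface in the unit ball of $\R^3$ and minimise the $L^\infty$-norm of the principal curvatures. We determine the infimum for every closed surface, which solves Gromov's minimal curvature problem for surfaces in the $3$-ball. It is $1$ for the sphere, $3$ for the torus, $1 + \sqrt{5}$ for the Klein bottle, $1 + 4/\sqrt{3}$ for all other surfaces of even Euler characteristic, and $4$ for all surfaces of odd Euler characteristic, including the projective plane.

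We also show that a sphere cannot be turned inside out within the unit ball while its principal curvatures stay below $4$ in absolute value.
\end{abstract}

\section{Introduction}

Let $X$ be a closed, connected surface, not necessarily orientable, and let $B$ be the closed unit ball in $\R^3$. For a smooth immersion $x \colon X \to \R^3$ with shape operator $A$, we consider the functional
\[
E(x) = \max_X |A|,
\]
where $|A|$ is the operator norm. Thus $E(x)$ is the largest absolute value of a principal curvature. It can be made small by scaling, but not if the surface is confined to $B$.

\begin{definition}
The \emph{minimal curvature} $\kappa(X)$ is the infimum of $E(x)$ over all smooth immersions $x \colon X \to B$.
\end{definition}

The problem of computing this topological invariant, and its counterparts in other dimensions, was posed by Gromov \cite{Gromov:22, Gromov:25}. We solve it for all surfaces.

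\begin{theorem} \label{thm:values}
For any closed, connected surface $X$,
\[
\kappa(X) = \begin{cases}
1 & \text{if $X$ is the sphere}, \\
3 & \text{if $X$ is the torus}, \\
1 + \sqrt{5} & \text{if $X$ is the Klein bottle}, \\
1 + 4/\sqrt{3} & \text{if $\chi(X)$ is even and negative}, \\
4 & \text{if $\chi(X)$ is odd}.
\end{cases}
\]
\end{theorem}

The first value is elementary, and the second comes out of the first step of our analysis. The substance of the theorem lies in the other three. For example, every Boy surface in $B$ has a principal curvature of absolute value at least $4$, and this bound is optimal, whereas any number above $1 + 4/\sqrt{3} \approx 3.31$ suffices for orientable surfaces of every genus.

Gromov \cite{Gromov:25} also asks about the topology of the space of immersions that satisfy a given curvature bound. Without such a bound, the sphere can be everted \cite{Smale:59}. We find the following obstruction.

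\begin{theorem} \label{thm:eversion}
Let $(x_t)_{t \in [0, 1]}$ be a smooth family of immersions $S^2 \to B$ with $x_0(z) = z$ and $x_1(z) = -z$. Then $E(x_t) \ge 4$ for some $t$.
\end{theorem}

We do not know whether the constant in Theorem \ref{thm:eversion} is sharp.

For the proofs, we rescale so that $|A| < 1$ and study the two parallel surfaces at distance $1$. Their distances from the origin increase along the same flow. In a ball of radius less than $4$, this allows us to cut $X$ along disjoint curves into orientable sheets, which shows that $\chi(X)$ is even. In a ball of radius less than $1 + 4/\sqrt{3}$, we then interpolate between the radial projections of the two parallel surfaces to immerse each sheet in $S^2$, in such a way that its boundary has a wide collar. The remaining bounds follow from spherical geometry. The matching examples consist of pieces of spheres and surfaces of revolution when $\chi(X)$ is even. When $\chi(X)$ is odd, they come from two linked tori that touch each other.

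The paper proceeds as follows. Section \ref{sct:literature} describes earlier work. After fixing the notation in Section \ref{sct:tools}, we split Theorem \ref{thm:values} into an obstruction theorem and an existence theorem in Section \ref{sct:main}. The former is proved in Sections \ref{sct:decomposition}--\ref{sct:obstructions}, with the proof of Theorem \ref{thm:eversion} at the end of Section \ref{sct:decomposition}. The latter is proved in Sections \ref{sct:even} and \ref{sct:odd}.

\section{The literature on immersions with small curvature} \label{sct:literature}

Most of the known sharp results concern high codimension. Gromov \cite{Gromov:22} constructed $n$-tori with normal curvatures $\sqrt{3n/(n + 2)}$ in unit balls of large dimension, and Petrunin \cite{Petrunin:24.1} proved that they are optimal. There are sharp results for Veronese embeddings by Petrunin \cite{Petrunin:24.2} and by Chow and Wan \cite{Chow-Wan:26}, and for $S^n \times S^1$ by Chodosh and Li \cite{Chodosh-Li:26}. Codimension two is the subject of a recent preprint \cite{codim2}.

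In codimension one, Gromov \cite{Gromov:22} gave a general construction which bounds $\kappa(X)$ independently of $X$. He also noted that a torus of revolution has $E = 3$ and asked whether a non-spherical hypersurface can do better \cite[1.1.H]{Gromov:22}. Surfaces with $|A| \le 1$ in an open ball of radius $2$ were studied by Qiu \cite{Qiu:25}. The lower bound for the torus is a relative of a sphere theorem for hypersurfaces of round spheres, due to Z\"uhlke \cite{Zuhlke:18}. As far as we know, the minimal curvature in $B$ had not been determined for any non-orientable surface or any surface of genus at least $2$.

Several of our arguments have precedents. Lagunov and Fet \cite{Lagunov-Fet:63} studied the largest ball enclosed by a surface with $|A| \le 1$. Both the use of a point with three nearest boundary points and the construction of examples from parallel sheets with round rims go back to that circle of ideas. Our parity argument is analogous to Thom's theorem \cite{Thom:56} that a surface of odd Euler characteristic has no map into the plane whose only singularities are folds. Tubes, and curves that switch between touching circles, are among Gromov's basic examples \cite{Gromov:25}, and the slowly varying spirals of Section \ref{sct:odd} are a form of the corrugations familiar from immersion theory. The homotopy in Lemma \ref{lem:bending} is due to Saldanha and Z\"uhlke \cite{Saldanha-Zuhlke:13}.

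\section{Tools and notation} \label{sct:tools}

It is convenient to fix the curvature bound and vary the ball.

\begin{definition}
Let $\rho > 1$. A smooth immersion $x \colon X \to \R^3$ is \emph{$\rho$-admissible} if $|A| < 1$ and $|x| < \rho + 1$ everywhere.
\end{definition}

By scaling, $X$ has a $\rho$-admissible immersion if, and only if, $\kappa(X) < \rho + 1$.

Given such an immersion, let $\hat{X}$ be the double cover of $X$ consisting of all unit normals. It has a unit normal field $\nu$, which orients it, and a covering involution $\iota$ with $\nu \circ \iota = -\nu$. It is disconnected exactly when $X$ is orientable. We use the induced metric and the sign convention $A = d\nu$. On $\hat{X}$, we define
\[
y = x - \nu, \qquad q = x + \nu, \qquad a = |y|, \qquad b = |q|.
\]
As $dy = I - A$ and $dq = I + A$ are positive definite, $y$ and $q$ are immersions with normal $\nu$. The involution $\iota$ exchanges $a$ and $b$, and
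\begin{equation} \label{eq:triangle}
|a - b| \le 2 \le a + b.
\end{equation}

Write $x = p\nu + \xi$ with $\xi$ tangential. Then $b^2 - a^2 = 4p$. The function $\frac{1}{2}|x|^2$ has the gradient $\xi$ and the Hessian $I - pA$, and
\begin{equation} \label{eq:gradients}
\tfrac{1}{2} \nabla a^2 = (I - A)\xi, \qquad \tfrac{1}{2} \nabla b^2 = (I + A)\xi.
\end{equation}
By a \emph{critical point} we mean a zero of $\xi$, and by a \emph{trajectory} an integral curve of $\xi$. It follows from \eqref{eq:gradients} that \emph{both $a$ and $b$ are strictly increasing along every non-constant trajectory}. At a critical point, $a = |p - 1|$ and $b = |p + 1|$. If $|p| \le 1$ there, then it is a non-degenerate local minimum of $|x|^2$; otherwise, $|a - b| = 2$.

In a triangle with sides $s$, $t$ and $2$, the angle between the first two sides is
\[
\varphi(s, t) = \arccos \frac{s^2 + t^2 - 4}{2st}.
\]
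We write $\varphi_1, \varphi_2$ for the partial derivatives. If the triangle is non-degenerate, then $-s\varphi_1$ is the cotangent of the angle opposite to $t$, and symmetrically for $\varphi_2$. Hence
\begin{equation} \label{eq:phi}
\begin{aligned}
& \text{$\varphi_1(s, t)$ has the sign of $t^2 - s^2 - 4$ and is strictly increasing in $t$}, \\
& \text{$\varphi_2(s, t)$ has the sign of $s^2 - t^2 - 4$ and is strictly increasing in $s$}.
\end{aligned}
\end{equation}
Away from the critical points, $0$, $y$ and $q$ form a non-degenerate triangle, $\varphi(a, b)$ is the angle between $y$ and $q$, and
\begin{equation} \label{eq:phi-2}
\varphi_2(a, b) = -\frac{p + 1}{b|\xi|}.
\end{equation}

For the constructions, we need three standard facts. First, the tube of radius $1$ about a space curve of curvature $k \le \frac{1}{2}$ is immersed and satisfies $|A| \le 1$. Indeed, its principal curvatures are $1$ and $-k\cos\vartheta/(1 - k\cos\vartheta)$, where $\vartheta$ is the angle from the principal normal.

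Second, we may work with \emph{piecewise smooth} surfaces. By this we mean immersed surfaces that consist of finitely many smooth pieces and are locally graphs of $C^1$-functions (hence of $C^{1, 1}$-functions).

\begin{lemma} \label{lem:smoothing}
If $X$ has a piecewise smooth immersion with $|x| \le R$ and with $|A| \le K$ on each piece, then $\kappa(X) \le KR$.
\end{lemma}

\begin{proof}
For the graph of $f$, the condition $|A| \le K$ reads
\[
|D^2 f(v, v)| \le K \sqrt{1 + |\nabla f|^2} \bigl(|v|^2 + \scp{\nabla f}{v}^2\bigr) \quad \text{for all } v,
\]
which is convex in $D^2 f$. Replace $f$ by $f + \eta(f_\epsilon - f)$, where $f_\epsilon$ is a mollification and $\eta$ is a cut-off function. As $\epsilon \to 0$, this changes $f$ by $o(1)$ in $C^1$, and the new Hessian is an average of nearby values of $D^2 f$ up to an error $o(1)$. Smooth parts remain smooth. After finitely many such steps we have a smooth immersion, which we rescale.
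\end{proof}

Third, parameters may be varied slowly.

\begin{lemma} \label{lem:slow}
Let $F(\,\cdot\,, \lambda) \colon \R^2 \to \R^3$ be a smooth family of immersions with $|A| \le 1$, periodic under a fixed lattice, where $\lambda$ ranges over a finite product of circles and compact intervals. Let $\epsilon > 0$. If the first and second derivatives of a function $\lambda(u)$ are sufficiently small, depending only on $F$ and $\epsilon$, then $u \mapsto F(u, \lambda(u))$ is an immersion with $|A| \le 1 + \epsilon$.
\end{lemma}

\begin{proof}
Its $2$-jets are close to the compact set of $2$-jets of the maps $F(\,\cdot\,, \lambda)$.
\end{proof}

\section{Main results} \label{sct:main}

The lower bounds in Theorem \ref{thm:values} take the following form.

\begin{theorem} \label{thm:obstructions}
Suppose that $X$ has a $\rho$-admissible immersion.
\begin{enumerate}
\item \label{itm:even} If $\rho < 3$, then $\chi(X)$ is even.
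\item \label{itm:nonnegative} If $\rho < 4/\sqrt{3}$, then $\chi(X) \ge 0$.
\item \label{itm:orientable} If $\rho < \sqrt{5}$, then $X$ is orientable.
\item \label{itm:sphere} If $\rho < 2$, then $X$ is a sphere.
\end{enumerate}
\end{theorem}

The next result says that there are no further obstructions.

\begin{theorem} \label{thm:existence}
Let $X$ be a closed, connected surface.
\begin{enumerate}
\item \label{itm:existence-even} If $X$ is the torus, then $\kappa(X) \le 3$. If $X$ is the Klein bottle, then $\kappa(X) \le 1 + \sqrt{5}$. If $\chi(X)$ is even and negative, then $\kappa(X) \le 1 + 4/\sqrt{3}$.
\item \label{itm:existence-odd} If $\chi(X)$ is odd, then $\kappa(X) \le 4$.
\end{enumerate}
\end{theorem}

Any closed surface in $B$ has $|A| \ge 1$ at a point farthest from the origin, so $\kappa(S^2) = 1$. Theorem \ref{thm:values} therefore follows from these two statements.

\section{Decomposition of an admissible surface} \label{sct:decomposition}

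Throughout Sections \ref{sct:decomposition}--\ref{sct:obstructions}, we consider a $\rho$-admissible immersion $x$.

Let $\Omega_+ \subseteq \hat{X}$ consist of all points whose forward trajectory meets $\{b > \rho\}$, together with all non-degenerate local minima of $|x|^2$ that have a punctured neighbourhood of such points. Let $\Omega_- = \iota(\Omega_+)$. Both sets are open.

\begin{lemma} \label{lem:types}
The sets $\Omega_+$ and $\Omega_-$ are disjoint, with $a < \rho$ in $\Omega_+$ and $b < \rho$ in $\Omega_-$. Every point with $\min\{a, b\} > \rho - 2$ belongs to one of them.
\end{lemma}

\begin{proof}
The function $\min\{a, b\}$ is strictly increasing along non-constant trajectories. So it attains its maximum at a critical point, where it equals $\bigl||p| - 1\bigr| < \rho$. Thus $\min\{a, b\} < \rho$ everywhere. If a trajectory meets $\{b > \rho\}$, then $a < \rho$ from that time on, and hence on the whole trajectory. The inequality extends to the local minima added to $\Omega_+$, because such trajectories emanate from them. The trajectory of a point of $\Omega_+$ therefore never meets $\{a > \rho\}$. As the added minima are isolated, the open sets $\Omega_\pm$ are disjoint.

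Suppose that $\min\{a, b\} > \rho - 2$ at $z$. If $z$ is not a non-degenerate local minimum, then its forward trajectory accumulates at a critical point that is not one either. There we have $|a - b| = 2$, and so $\max\{a, b\} > \rho$. Hence $z \in \Omega_+ \cup \Omega_-$. If $z$ is a non-degenerate local minimum, then this argument applies to all points of a punctured disc about $z$. Being connected, the punctured disc lies in one of the two sets, and then so does $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstructions}\ref{itm:sphere}]
If $\rho < 2$, then $\hat{X}$ is the disjoint union of $\Omega_+$ and $\Omega_-$, so $X$ is diffeomorphic to $\Omega_+$. In this set, $\scp{q}{\nu} = \frac{1}{4}(b^2 - a^2 + 4) > 0$. Hence $q/b \colon \Omega_+ \to S^2$ is a local diffeomorphism, and thus a diffeomorphism.
\end{proof}

Now suppose that $2 < \rho < 3$ and $\rho - 2 < c < 4 - \rho$. Define
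\[
\Gamma_+ = \Omega_+ \cap \{b = c\}, \qquad \Gamma_- = \Omega_- \cap \{a = c\} = \iota(\Gamma_+),
\]
and
\[
P = \{a \le \rho - 2\} \cup \bigl(\Omega_+ \cap \{b \ge c\}\bigr) \cup \bigl(\Omega_- \cap \{a \le c\}\bigr).
\]

\begin{proposition} \label{prp:sheets}
Suppose that $c$ is a regular value of $b$, and hence of $a$. Then $P$ is a compact surface whose boundary is the disjoint union of $\Gamma_+$ and $\Gamma_-$. Furthermore, $P \cup \iota(P) = \hat{X}$ and $P \cap \iota(P) = \partial P$. In particular, $\chi(X) = \chi(P)$.
\end{proposition}

\begin{proof}
By \eqref{eq:triangle}, the inequality $a \le \rho - 2$ implies that $a < c < b$, and symmetrically. So by Lemma \ref{lem:types}, the four open sets
\[
\{a < c < b\}, \qquad \{b < c < a\}, \qquad \Omega_+, \qquad \Omega_-
\]
cover $\hat{X}$. The first is contained in $P \setminus \iota(P)$ and the second in $\iota(P) \setminus P$. In $\Omega_+$, the sets $P$ and $\iota(P)$ are given by $b \ge c$ and $b \le c$, respectively. In $\Omega_-$, they are given by $a \le c$ and $a \ge c$. This proves the first two statements. As $\partial P$ consists of circles, we obtain $2\chi(X) = \chi(\hat{X}) = 2\chi(P)$.
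\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstructions}\ref{itm:even}]
Increasing $\rho$ if necessary, we may assume that $2 < \rho < 3$. Choose $c$ by Sard's theorem. The surface $P$ is orientable, and it has an even number of boundary circles because $\Gamma_- = \iota(\Gamma_+)$. So $\chi(P)$ is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eversion}]
Suppose that $E(x_t) < 4$ for all $t$. After scaling, all $x_t$ are $\rho$-admissible for some $\rho \in (2, 3)$. After a small translation, $0$ is a regular value of $(z, t) \mapsto x_t(z)$. Choose $\nu$ continuously in $(z, t)$, pointing outwards for $t = 0$ and thus inwards for $t = 1$, and work on the corresponding component of $\hat{X}$. Take $c = 1$. Let $n_\pm(t)$ be the number of components of $\Gamma_\pm$, and let $m(t)$ be the degree of $x_t/|x_t|$. We claim that
\[
m + n_+ - n_-
\]
has the same value at all times when $x_t$ omits $0$.

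Within $\{\min\{a, b\} > \rho - 2\}$, membership of $\Omega_+$ or $\Omega_-$ is an open condition in $(z, t)$. For a point whose trajectory meets $\{b > \rho\}$ or $\{a > \rho\}$, this follows from continuous dependence. For any other point, a small disc about it contains a point of the first kind, and it lies entirely in one of the two sets at each nearby time. Hence $\Gamma_+$ sweeps out an open and closed subset of $\{b = 1\} \subseteq S^2 \times [0, 1]$, and $n_+$ can change only when $\Gamma_+$ contains a critical point. There $p = 0$ or $p = -2$, and the second case is excluded because $a < 3$ in $\Omega_+$. The same reasoning applies to $\Gamma_-$.

So $m$, $n_+$ and $n_-$ change only because of the finitely many zeros of $x$. At such a zero, $a^2$ and $b^2$ have non-degenerate minima with the value $1$, and
\[
\partial_t b^2 = -\partial_t a^2 = 2\scp{\partial_t x}{\nu} \neq 0.
\]
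Suppose that this number is positive; otherwise, reverse the time. Then $m$ increases by $1$, a circle of $\{b = 1\}$ disappears, and a circle of $\{a = 1\}$ appears. If the zero is in $\Omega_+$, then $n_+$ decreases by $1$. If it is in $\Omega_-$, then $n_-$ increases by $1$. This proves the claim.

For $t = 0$, we have $b > 1$ and $a < \rho$ everywhere, so $n_+ = n_- = 0$, while $m = 1$. For $t = 1$, we similarly have $n_+ = n_- = 0$, but $m = -1$. This is a contradiction.
\end{proof}

\section{Projection onto the sphere} \label{sct:projection}

In this section, we assume that $2 < \rho < 4/\sqrt{3}$ and set
\[
c = \sqrt{\rho^2 - 4}, \qquad \beta = \varphi(\rho, c) = \arcsin \frac{2}{\rho}, \qquad \gamma = \varphi(\rho, \rho) = 2\arcsin \frac{1}{\rho}.
\]
Then $\rho - 2 < c < 4 - \rho$. We also assume that $c$ and $\rho$ are regular values of $b$. By Sard's theorem, this can be achieved by increasing $\rho$ slightly.

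Since $\cos \varphi(s, \rho) = (s + c^2/s)/(2\rho)$, we have
\begin{equation} \label{eq:gamma}
\varphi(s, \rho) \ge \gamma \quad \text{for } c^2/\rho \le s \le \rho.
\end{equation}
This range includes $[2 - c, \rho]$, because $c/\rho < \frac{1}{2}$ and $\frac{3}{2} c < \sqrt{3}$.

\begin{proposition} \label{prp:spherical}
For any sufficiently small $\delta > 0$, there exists a compact surface $Z$ with smooth boundary and with a metric of constant curvature $1$, which is homeomorphic to $P$ and has the following properties.
\begin{enumerate}
\item \label{itm:short} Every path of length less than $2\beta - 2\delta$ with end points on $\partial Z$ is homotopic, relative to its end points, to a path in $\partial Z$.
\item \label{itm:mixed} Every path between the parts of $\partial Z$ corresponding to $\Gamma_+$ and $\Gamma_-$ has length at least $2\beta + \gamma - 2\delta$.
\end{enumerate}
\end{proposition}

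The metric will be pulled back from $S^2$ by a map that interpolates between $q/b$ and $y/a$. We first differentiate such maps.

At a non-critical point $z$, let $v_1 = \xi/|\xi|$ and $v_2 = \nu \times v_1$. This is a positively oriented tangent frame, and $v_2$ is normal to the plane spanned by $y$ and $q$. Let $J = v_2 \times \cdot\,$ be the rotation by $\pi/2$ in this plane. Then $Jq = (p + 1)v_1 - |\xi|\nu$, and so $\scp{y}{Jq} = 2|\xi| > 0$. For $0 \le \psi \le \varphi(a, b)$, define
\[
\Phi(z, \psi) = \frac{\cos\psi \, q + \sin\psi \, Jq}{b}.
\]
This unit vector moves from $q/b$ to $y/a$ as $\psi$ increases. Thus it equals $(x + t\nu)/|x + t\nu|$ for some $t = t(z, \psi) \in [-1, 1]$. Consider the $1$-form $\omega = \scp{d\Phi}{v_2}$. The area form of $S^2$ pulls back to $\scp{d\Phi}{J\Phi} \wedge \omega$.

\begin{lemma} \label{lem:derivative}
The identity
\begin{equation} \label{eq:dPhi}
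\scp{d\Phi}{J\Phi} = d\psi - \varphi_2(a, b) \, db
\end{equation}
holds. The form $\omega$ has no $d\psi$-component, and for every $\psi$, the $2$-forms $da \wedge \omega$ and $db \wedge \omega$ on $\hat{X}$ are positive.
\end{lemma}

\begin{proof}
By \eqref{eq:gradients},
\[
\scp{d\Phi}{J\Phi} - d\psi = \frac{\scp{dq}{Jq}}{b^2} = \frac{p + 1}{b^2} \scp{(I + A)v_1}{\cdot\,} = \frac{p + 1}{b|\xi|} \, db,
\]
so \eqref{eq:dPhi} follows from \eqref{eq:phi-2}. As $v_2$ is orthogonal to $x$ and $\nu$, we have
\[
\omega = \frac{\scp{(I + tA)v_2}{\cdot\,}}{|x + t\nu|}.
\]
Thus $(da \wedge \omega)(v_1, v_2)$ and $(db \wedge \omega)(v_1, v_2)$ are positive multiples of $\det(I + DA)$, with $D = \diag(-1, t)$ and $D = \diag(1, t)$, respectively, in the basis $(v_1, v_2)$. These determinants are positive because $|DA| < 1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:spherical}]
Let
\[
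L = P \cap \{b \le \rho\}, \qquad C = \{b = \rho\}, \qquad N = \{b \ge \rho\}.
\]
In $N$, we have $a > \rho - 2$, because equality would give a critical point on $C$. Hence $N \subseteq \Omega_+$ by Lemma \ref{lem:types}. In particular, $N$ lies in the interior of $P$, and $a < \rho \le b < \rho + 2$ in $N$.

\emph{Step 1: the map on $L$.} At every point of $L$, either $a \le c < 2$, or $a < \rho$ and $b \ge c$. In both cases, $\scp{q}{\nu} = \frac{1}{4}(b^2 - a^2 + 4) > 0$. So $q/b$ is an orientation-preserving immersion $L \to S^2$.

\emph{Step 2: the map on $N$.} By \eqref{eq:phi}, we have $\varphi(a, b) > \varphi(\rho, b)$ on the compact set $N \cap \{a^2 \ge b^2 - 4\}$. Let $\delta$ be so small that
\begin{equation} \label{eq:delta}
\varphi(a, b) > \varphi(\rho, b) + \delta \quad \text{on } N \cap \{a^2 \ge b^2 - 4\},
\end{equation}
and also $\delta < \gamma$ and $\delta < \varphi(\rho, b)$ on $N$. Choose a smooth, convex function $h$ with $h(r) = |r|$ for $|r| \ge \delta$, and consider the regularised minimum $\mu(s, t) = \frac{1}{2}(s + t - h(s - t))$. Its partial derivatives $\mu_1, \mu_2$ are non-negative with sum $1$, and
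\begin{equation} \label{eq:mu}
\min\{s, t - \delta\} \le \mu(s, t) \le \min\{s, t\}.
\end{equation}
On $N$, we use the map $\Phi(z, \Psi(z))$ with
\[
\Psi = \mu\bigl(\varphi(a, b), \varphi(\rho, b)\bigr).
\]
By \eqref{eq:mu}, we have $0 < \Psi \le \varphi(a, b)$ at the non-critical points. There the area form pulls back to
\[
\Bigl(\mu_1 \varphi_1(a, b) \, da + \mu_2 \bigl(\varphi_2(\rho, b) - \varphi_2(a, b)\bigr) \, db\Bigr) \wedge \omega
\]
by \eqref{eq:dPhi}. We know from \eqref{eq:phi} that $\varphi_2(\rho, b) > \varphi_2(a, b)$. If $\mu_1 > 0$, then $a^2 < b^2 - 4$ by \eqref{eq:delta}, and so $\varphi_1(a, b) > 0$. Hence this $2$-form is positive by Lemma \ref{lem:derivative}.

At a critical point in $N$, we have $p > 1$ and $\varphi(a, b) = 0$. Nearby, $\Psi = \varphi(a, b)$, so our map is $y/a$, and $\scp{y}{\nu} = p - 1 > 0$. Thus we have an orientation-preserving immersion on all of $N$.

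\emph{Step 3: the surface $Z$.} Cut $P$ along $C$ and insert the strips
\[
\{(z, \psi) \colon z \in C, \ 0 \le \psi \le \Psi(z)\},
\]
with $\psi = 0$ attached to $L$ and $\psi = \Psi$ attached to $N$. Along $\Gamma_-$, attach the strips
\[
\{(z, \psi) \colon z \in \Gamma_-, \ 0 \le \psi \le \varphi(c, b(z))\}
\]
at $\psi = 0$. The resulting surface $Z$ is homeomorphic to $P$. We map the strips to $S^2$ by $\Phi$. Together with Steps 1 and 2, this gives a continuous map $Z \to S^2$, which we also call $\Phi$.

By Lemma \ref{lem:derivative}, the form $\omega$ is positive on $C$ and on $\Gamma_-$ when these curves are oriented as parts of $\partial L$. On the strips, the area form pulls back to $d\psi \wedge \omega$, which is therefore positive for the orientation of $Z$. So $\Phi$ is an orientation-preserving immersion of each piece, up to the boundary. As the pieces meet along disjoint smooth curves, $\Phi$ is locally injective. We give $Z$ the smooth structure and the metric for which $\Phi$ is a local isometry. A continuous function $f$ is then $1$-Lipschitz along paths if $|df| \le |\scp{d\Phi}{J\Phi}|$ on each piece.

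\emph{Step 4: the collars.} On the strips over $\Gamma_-$, the function $\varphi(c, b) - \psi$ is $1$-Lipschitz by \eqref{eq:dPhi}. It vanishes on $\partial Z$. At the other end, it equals $\varphi(c, b) \ge \varphi(c, \rho) = \beta$, because $b < \rho$ in $\Omega_-$ and $\varphi_2(c, \cdot\,) < 0$. We call these strips the \emph{negative collars}. A path that crosses one of them has length at least $\beta$.

Every trajectory from $\Gamma_+$ reaches $C$, by the definition of $\Omega_+$. These arcs fill a set $H \cong \Gamma_+ \times [c, \rho]$, which is a union of components of $L$. We have $a \ge 2 - c$ on $\Gamma_+$ by \eqref{eq:triangle}, and hence on $H$. So \eqref{eq:gamma} gives
\begin{equation} \label{eq:end-of-H}
\varphi(a, \rho) \ge \gamma \quad \text{on } H \cap C.
\end{equation}
The \emph{positive collars} are the annuli formed by $H$ and the strips over $H \cap C$. Define $f = \beta - \varphi(\rho, b)$ on $H$ and $f = \beta - \gamma + \psi$ on these strips. On $H$, we have $\varphi_2(a, b) < \varphi_2(\rho, b) \le 0$ by \eqref{eq:phi}. Thus $f$ is $1$-Lipschitz by \eqref{eq:dPhi}. It vanishes on $\Gamma_+$, and it is at least $\beta - \delta$ at the other end, by \eqref{eq:mu} and \eqref{eq:end-of-H}. So a path that crosses a positive collar has length at least $\beta - \delta$.

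The collars are pairwise disjoint. A path as in \ref{itm:short} therefore stays in one of them, which proves that statement.

\emph{Step 5: the distance between the two kinds of collars.} On the closure of the complement of the collars, define
\[
g = \begin{cases}
\min\{\varphi(a, \rho), \gamma - \delta\} & \text{on $N$}, \\
\min\{\psi, \gamma - \delta\} & \text{on the strips over $C \setminus H$}, \\
0 & \text{on $L \setminus H$}.
\end{cases}
\]
This function is continuous by \eqref{eq:mu}, and it is $1$-Lipschitz on the strips by \eqref{eq:dPhi}. Consider a point of $N$ with $\varphi(a, \rho) < \gamma - \delta$. As $\varphi(a, t) - \varphi(\rho, t)$ is decreasing in $t$ by \eqref{eq:phi}, we have
\[
\varphi(a, b) - \varphi(\rho, b) \le \varphi(a, \rho) - \gamma < -\delta.
\]
Hence $\Psi = \varphi(a, b)$ nearby, and $\scp{d\Phi}{J\Phi} = \varphi_1(a, b) \, da$ unless the point is critical (in which case $dg = 0$). Moreover, $a < c^2/\rho < c$ by \eqref{eq:gamma}, so \eqref{eq:phi} gives $0 < \varphi_1(a, \rho) \le \varphi_1(a, b)$. Thus $g$ is $1$-Lipschitz on $N$, too.

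Now $g = \gamma - \delta$ where the positive collars end, by \eqref{eq:end-of-H}, and $g = 0$ where the negative collars end. So a path as in \ref{itm:mixed} has length at least $(\beta - \delta) + (\gamma - \delta) + \beta$.
\end{proof}

\section{Proof of Theorem \ref{thm:obstructions}} \label{sct:obstructions}

It remains to prove statements \ref{itm:nonnegative} and \ref{itm:orientable}. The first of them relies on the following fact.

\begin{lemma} \label{lem:tripod}
Let $Z$ be a compact, connected, orientable surface with smooth boundary and constant curvature $1$. If $\chi(Z) < 0$, then there is a path of length at most $2\pi/3$ with end points on $\partial Z$ that is not homotopic, relative to its end points, to a path in $\partial Z$.
\end{lemma}

\begin{proof}
The boundary is non-empty by the Gauss--Bonnet theorem. Let $\tilde{Z}$ be the universal cover. Its boundary is a locally finite union of lines, and its interior is homeomorphic to a plane. For a boundary line $\ell$, let $d_\ell$ be the distance from $\ell$, and let $d = \min_\ell d_\ell$, which is a bounded function. For $\ell \neq \ell'$, the sets $\{d_\ell \le r, \ d_{\ell'} \le r\}$ are compact, as we see by comparison with a hyperbolic metric on $Z$ with geodesic boundary.

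We claim that there is a point where $d = d_\ell$ for three different lines. Suppose not. Since $\tilde{Z}$ is connected, there are two lines $\ell \neq \ell'$ such that $K = \{d_\ell = d_{\ell'} = d\}$ is non-empty. This is a compact subset of the interior, and by assumption it has a compact neighbourhood $U$ in which $d = \min\{d_\ell, d_{\ell'}\}$. In $U$, the function $f = d_\ell - d_{\ell'}$ vanishes only on $K$, so $|f| \ge \epsilon > 0$ on the frontier of $U$. Define a continuous map $\tilde{Z} \to \R/2\epsilon\Z$ to be $f$ on $U \cap \{|f| < \epsilon\}$ and $\epsilon$ elsewhere. Its zero set is $K$.

Choose $o \in K$ and shortest paths from $o$ to $\ell$ and to $\ell'$. As geodesics do not branch, $f$ is negative on the first and positive on the second, except at $o$. Their other ends can be joined by a path avoiding $K$, because $K$ is a compact subset of a plane. We obtain a loop whose image in $\R/2\epsilon\Z$ meets $0$ exactly once and crosses it there. Its degree is $\pm 1$, which is impossible because $\tilde{Z}$ is simply connected.

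So there is a point $o$ with three nearest boundary lines, at some distance $r \le \pi$. The exponential map at $o$ is defined on the closed disc of radius $r$. It maps the boundary circle to a closed curve of length $2\pi \sin r \le 2\pi$ that meets all three lines. Some arc of this curve joins two different lines and has length at most $2\pi/3$. We project it to $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstructions}\ref{itm:nonnegative}]
Increasing $\rho$ if necessary, we are in the situation of Section \ref{sct:projection}. As $\rho < 4/\sqrt{3}$, we have $\beta > \pi/3$. Choose $\delta$ with $2\beta - 2\delta > 2\pi/3$. By Proposition \ref{prp:spherical}\ref{itm:short} and Lemma \ref{lem:tripod}, no component of $Z$ has negative Euler characteristic. Hence $\chi(X) = \chi(P) = \chi(Z) \ge 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstructions}\ref{itm:orientable}]
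Again we may use Section \ref{sct:projection}, now with $\rho < \sqrt{5}$. Then $\sin^2 \beta + \sin^2(\gamma/2) = 5/\rho^2 > 1$, so $2\beta + \gamma - 2\delta > \pi$ for small $\delta$.

Suppose that a component of $P$ meets both $\Gamma_+$ and $\Gamma_-$. A shortest path in $Z$ between the corresponding two parts of $\partial Z$ meets $\partial Z$ only at its ends. It is thus a minimising geodesic in curvature $1$ and has length at most $\pi$. This contradicts Proposition \ref{prp:spherical}\ref{itm:mixed}.

So if $P_\pm$ is the union of the components of $P$ that meet $\Gamma_\pm$, then $\partial P_\pm = \Gamma_\pm$. By Proposition \ref{prp:sheets}, the set $P_+ \cup \iota(P_-)$ is open and closed in $\hat{X}$. It contains $\Gamma_+$ and is disjoint from $\Gamma_-$, so $\hat{X}$ is disconnected if these curves are non-empty. If they are empty, then $\hat{X}$ is the disjoint union of $P$ and $\iota(P)$. In either case, $X$ is orientable.
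\end{proof}

\section{Surfaces of even Euler characteristic} \label{sct:even}

Let $\rho > 2$, and again set $c = \sqrt{\rho^2 - 4}$ and $\beta = \arcsin(2/\rho)$. For $u \in S^2$, let $D_u \subseteq S^2$ be the open cap with centre $u$ and angular radius $\beta$. We use three kinds of pieces.

A \emph{sheet} with holes $u_1, \dotsc, u_j$ is a surface $(\rho \pm 1)(S^2 \setminus \bigcup_i D_{u_i})$, where the caps have disjoint closures. It is called outer or inner according to the sign.

The other two pieces are surfaces of revolution about $\R u$. We describe their profiles in the coordinates $(r, h)$, where $r$ is the distance from the axis and $h$ is the height in the direction $u$. The point $(2, c)$ has the norm $\rho$ and makes the angle $\beta$ with $u$. So the unit circle about $(2, c)$ touches the spheres of radius $\rho \pm 1$ at two points above $\partial D_u$. The \emph{rim} with axis $u$ is generated by the semicircle that runs clockwise from the inner to the outer of these points, on the side facing the axis. It joins an inner and an outer sheet with the hole $u$ to form a piecewise smooth surface.

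If $\rho \ge \sqrt{5}$, then $c \ge 1$, and we can also define the \emph{twisted rim} with axis $u$. Its profile begins like that of the rim and continues clockwise around the same circle. It then passes along a common tangent through $(2, 0)$ to the unit circle about $(2, -c)$, and follows that circle anticlockwise to its point farthest from the origin. The twisted rim joins an inner sheet with the hole $u$ to an outer sheet with the hole $-u$.

Both profiles have curvature at most $1$ and satisfy $r \ge 1$. Hence all three pieces satisfy $|A| \le 1$ and $|x| \le \rho + 1$. Choose the normal pointing towards the origin on inner sheets and away from it on outer sheets. This choice extends continuously across a rim. It does not extend across a twisted rim, where a continuous normal points towards the origin at both ends or at neither.

\begin{proof}[Proof of Theorem \ref{thm:existence}\ref{itm:existence-even}]
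For $g \ge 1$, we define a connected, bipartite graph. For $g = 1$, it has two vertices and two edges. For $g \ge 2$, it is a cycle of length $2g - 2$ with every second edge doubled, so every vertex has degree $3$. Label the edges by unit vectors so that the labels at each vertex are distinct. For $g = 1$, use two opposite vectors; for $g \ge 2$, use three vectors at mutual angles $2\pi/3$. The corresponding caps have disjoint closures if $\rho > 2$ in the first case and if $\rho > 4/\sqrt{3}$ in the second.

Take a sheet for each vertex, inner or outer according to the bipartition, with the labels of the adjacent edges as holes. Take a rim for each edge. These pieces form an orientable closed surface with $\chi = 2 - 2g$. By Lemma \ref{lem:smoothing}, its minimal curvature is at most $\rho + 1$. This proves the orientable cases.

Now suppose also that $\rho \ge \sqrt{5}$. Then $\sin^2 \beta \le \frac{4}{5} < \sin^2 \frac{3\pi}{8}$, so $2\beta < 3\pi/4$. Choose an edge that lies on a cycle, with the label $u$. Let $u_0 = -u, u_1, \dotsc, u_4$ be points on a great circle, advancing by $3\pi/4$ at each step. Then $u_4 = u$. Start with the twisted rim with axis $u$. For $i = 1, \dotsc, 4$, attach a sheet with the holes $u_{i - 1}$ and $u_i$, outer for odd $i$ and inner for even $i$, followed by the rim with axis $u_i$. The result is an annulus that agrees with the rim with axis $u$ near both ends. We substitute it for the rim of the chosen edge. This leaves $\chi$ unchanged, but makes the surface non-orientable. Taking $\rho = \sqrt{5}$ for $g = 1$, and letting $\rho \searrow 4/\sqrt{3}$ for $g \ge 2$, we obtain the remaining cases.
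\end{proof}

\section{Surfaces of odd Euler characteristic} \label{sct:odd}

In this section, we construct a M\"obius band in the ball of radius $4$ and extend it until its boundary can be attached to a sheet. The extension uses the bending of a multiply covered equator from \cite{Saldanha-Zuhlke:13}, whose short proof we recall.

\begin{lemma} \label{lem:bending}
Let $k$ be odd. A great circle traversed $k$ times can be deformed into a simple great circle through a smooth family of immersed closed curves in $S^2$ whose curvature in $\R^3$ is less than $\frac{3}{2}$.
\end{lemma}

\begin{proof}
It suffices to connect the multiplicities $j$ and $j + 2$ for $j \ge 1$. Let $\vartheta = \pi j/(j + 1) \in [\pi/2, \pi)$, and let $p_i$ be the point of longitude $i\vartheta$ on the equator, for $i$ modulo $2j + 2$. Given $s \in [0, \pi]$, join $p_i$ to $p_{i + 1}$ by the circular arc in $S^2$ that leaves $p_i$ at the angle $(-1)^i s$ to the equator. It arrives at the opposite angle, so these congruent arcs form a closed $C^{1, 1}$-curve. For $s = 0$, it covers the equator $j$ times. For $s = \pi$, it runs backwards along the equator and has the length $(2j + 2)(2\pi - \vartheta) = 2\pi(j + 2)$. Every arc has a chord of length at least $\sqrt{2}$, and hence curvature at most $\sqrt{2} < \frac{3}{2}$. Finally, we parametrise the curves with constant speed, mollify them slightly, and project back to $S^2$.
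\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}\ref{itm:existence-odd}]
Fix $\epsilon > 0$ and an integer $g \ge 0$. By Lemma \ref{lem:smoothing}, it suffices to construct a piecewise smooth closed surface with $\chi = 1 - 2g$ such that
\begin{equation} \label{eq:goal}
|x| \le 4 \quad \text{and} \quad |A| \le 1 + \epsilon.
\end{equation}

\emph{Step 1: two linked tori.} Let $(e_1, e_2, e_3)$ be the standard basis. Let $Q(s)$ be the rotation by the angle $s$ about $\R(e_1 + e_2)$, and let $\sigma = Q(\pi)$, so that $\sigma(x_1, x_2, x_3) = (x_2, x_1, -x_3)$. Define
\begin{align*}
F(\alpha, \theta) & = \bigl((2 - \cos\theta)\sin\alpha, \ \sin\theta, \ 1 - (2 - \cos\theta)\cos\alpha\bigr), \\
\tilde{F}(\alpha, \theta) & = \sigma F(\theta, \alpha) = \bigl(\sin\alpha, \ (2 - \cos\alpha)\sin\theta, \ (2 - \cos\alpha)\cos\theta - 1\bigr).
\end{align*}
These maps parametrise the unit tubes about two circles of radius $2$ with centres $\pm e_3$. So $|A| \le 1$ for both, and $|F - e_3| \le 3$ and $|\tilde{F} + e_3| \le 3$. Furthermore,
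\begin{equation} \label{eq:contact}
\begin{aligned}
F & = \tilde{F} \quad \text{and} \quad \partial_\theta \tilde{F} = (2 - \cos\alpha) \, \partial_\theta F && \text{if } \theta \in 2\pi\Z, \\
F & = \tilde{F} \quad \text{and} \quad \partial_\alpha F = (2 - \cos\theta) \, \partial_\alpha \tilde{F} && \text{if } \alpha \in 2\pi\Z.
\end{aligned}
\end{equation}
We may therefore switch from one map to the other along these lines and obtain a piecewise smooth surface.

\emph{Step 2: the M\"obius band.} Consider the glide reflection $S(\alpha, \theta) = (\theta + 2\pi, \alpha)$. The images of the segment $[0, 2\pi] \times \{0\}$ under all powers of $S$ form a staircase, whose two sides are exchanged by $S$. Set $\tau = \alpha - \theta$, so that $0 \le \tau \le 2\pi$ on the staircase. Let $G = F$ on the side containing $\{\tau > 2\pi\}$ and $G = \tilde{F}$ on the other. Then $G \circ S = \sigma G$.

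For an odd integer $k > 0$, define
\[
x = Q(\lambda) G, \qquad \lambda = \frac{\alpha - \sin\alpha + \theta - \sin\theta}{2k}.
\]
As $\lambda \circ S^k = \lambda + \pi$, we have $x \circ S^k = Q(\lambda) \sigma^{k + 1} G = x$. Since $\partial_\theta \lambda = 0$ for $\theta \in 2\pi\Z$ and $\partial_\alpha \lambda = 0$ for $\alpha \in 2\pi\Z$, the relations \eqref{eq:contact} also hold for $Q(\lambda)F$ and $Q(\lambda)\tilde{F}$. The derivatives of $\lambda$ are of order $1/k$. So for large $k$, Lemma \ref{lem:slow} shows that $x$ is a piecewise smooth immersion of the M\"obius band $\{-\pi \le \tau \le 3\pi\}/S^k$ satisfying \eqref{eq:goal}.

Near the boundary, we have the coordinates $\tau \le 3\pi$ and $\theta \in \R/2\pi k\Z$, and
\[
\lambda = \frac{\theta}{k} + \frac{\tau - \sin(\tau + \theta) - \sin\theta}{2k}.
\]
From now on, we extend the surface to larger values of $\tau$. We first remove the second term in $\lambda$ with a fixed cut-off function of $\tau$. For large $k$, this preserves \eqref{eq:goal}, and the surface now ends with $x = Q(\theta/k) F(\tau + \theta, \theta)$.

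\emph{Step 3: removing the rotation.} Let $\mathcal{M}$ be the set of all orientation-preserving rigid motions $M$ of $\R^3$ with $|M(e_3)| \le 1$. Then $|M \circ F| \le 4$ for $M \in \mathcal{M}$. As $\mathcal{M} \cong \mathrm{SO}(3) \times B$, its fundamental group is $\Z/2\Z$. Let $T(s) \in \mathcal{M}$ be the rotation about the axis of the first torus with $T(s)F(\alpha, \theta) = F(\alpha + s, \theta)$. For $s \in \R/2\pi\Z$, the loop $Q(s)$ is homotopic in $\mathcal{M}$ to $T(-s)$, and the constant loop at the identity is homotopic to $T(-2s)$. Fix smooth homotopies $\Lambda_1(s, r)$ and $\Lambda_2(s, r)$, respectively, with $r \in [0, 1]$, which are independent of $r$ near $0$ and $1$.

For an integer $j$ with $0 \le j \le k$, consider the cylinder
\begin{equation} \label{eq:cylinder}
x = \Lambda_i\Bigl(\frac{\theta}{k}, \frac{\tau - \tau_0}{k}\Bigr) F\Bigl(\tau + \frac{j\theta}{k}, \theta\Bigr), \qquad \tau_0 \le \tau \le \tau_0 + k.
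\end{equation}
In the local coordinates $(\tau + j\theta/k, \theta)$, the arguments of $\Lambda_i$ are affine functions with gradients of norm at most $2/k$. So by Lemma \ref{lem:slow}, all of these cylinders satisfy \eqref{eq:goal} once $k$ is large. We now fix $k$.

We attach \eqref{eq:cylinder} with $i = 1$ and $j = k$, after which the surface ends with $F(\tau + (k - 1)\theta/k, \theta)$. Then we attach \eqref{eq:cylinder} with $i = 2$ and $j = k - 1, k - 3, \dotsc, 2$ in turn. Each of these cylinders lowers $j$ by $2$, so finally the surface ends with $F(\tau, \theta)$. At a value $\tau \in 2\pi\Z$, we use \eqref{eq:contact} to switch to $\tilde{F}(\tau, \theta)$.

\emph{Step 4: unwinding the core.} For an immersed curve $\zeta \colon \R/2\pi k\Z \to S^2$, let
\[
F_\zeta(\tau, \theta) = (3 - \cos\tau) \, \zeta(\theta) + \sin\tau \, \frac{\zeta'(\theta) \times \zeta(\theta)}{|\zeta'(\theta)|}.
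\]
This is the unit tube about $3\zeta$. It satisfies $|F_\zeta| \le 4$, and $|A| \le 1$ if $\zeta$ has curvature at most $\frac{3}{2}$. For the $k$-fold great circle $\zeta_0(\theta) = (0, \sin\theta, \cos\theta)$, we have
\[
\tilde{F} = (2 - \cos\tau) \, \zeta_0 + \sin\tau \, e_1 - e_3, \qquad F_{\zeta_0} = (3 - \cos\tau) \, \zeta_0 + \sin\tau \, e_1.
\]
We deform the first map into the second by translating it and then increasing the radius of the core from $2$ to $3$. Next we deform $\zeta_0$ into a simple great circle by Lemma \ref{lem:bending}, and shrink that to a circle of Euclidean radius $\frac{2}{3}$ about some $u \in S^2$. This gives a smooth one-parameter family of doubly periodic immersions with $|x| \le 4$ and $|A| \le 1$. We let the parameter be a sufficiently slowly varying function of $\tau$. By Lemma \ref{lem:slow}, this extends our surface subject to \eqref{eq:goal}.

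\emph{Step 5: closing the surface.} Use the notation of Section \ref{sct:even} with $\rho = 3$. The surface now winds around the torus of revolution that contains the rim with axis $u$. We stop at a value $\tau \in \pi\Z$ where it has just traversed this rim. We then have a M\"obius band that can be attached to the hole $u$ of a sheet, of radius $2$ or $4$ as the case may be.

Take the orientable surface of genus $g$ from Section \ref{sct:even} for $\rho = 3$, but with labels chosen from $\pm u', \pm u''$, where $(u, u', u'')$ is orthonormal. (For $g = 0$, take a single sphere of the required radius.) This is possible because $\beta = \arcsin \frac{2}{3} < \pi/4$. For the same reason, we can cut the additional hole $u$ into one sheet of the required radius. Attaching the M\"obius band there, we obtain a closed surface with $\chi = 1 - 2g$ that satisfies \eqref{eq:goal}.
\end{proof}

\end{document}
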